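\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
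\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title[Orbits of representations of small energy]{Mapping class group orbits
of surface group representations of small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of the mapping class group on representations of a closed
surface group in a simple Lie group, by means of the $L^2$-norm of the Higgs
field. Suppose that the genus is large and that the energy, measured in a
hyperbolic metric with injectivity radius bounded below, is less than a fixed
multiple of the genus. We prove that in this range the topological type is the
only invariant of the action on irreducible representations: for each type the
action is ergodic, and every representation with non-discrete image has a dense
orbit. This applies to $\PU(p,q)$ for a positive proportion of the Toledo
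invariants. We also prove that two representations with dense image can be made
arbitrarily close on fixed finite coverings if and only if their normalised
Toledo invariants agree.
\end{abstract}

\maketitle

\section{Introduction}

A representation of the fundamental group of a closed oriented surface in a Lie
group $G$ can be changed in two ways: it can be deformed, and it can be composed
with a homeomorphism of the surface. Deformations are studied very effectively
through Higgs bundles. Following Hitchin \cite{Hi}, one fixes a complex
structure and looks at the low values of the $L^2$-norm of the Higgs field. For
$\U(p,q)$ this shows that the topological type is the only obstruction to
deforming one representation into another. The result is due to Bradlow,
Garc\'{\i}a-Prada, Gothen and Heinloth \cite{BGG,BGGH} for closed surfaces, and
to Garc\'{\i}a-Prada, Logares and Mu\~noz \cite{GLM} for punctured surfaces of
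positive genus with generic weights.

The corresponding question for homeomorphisms is to describe the orbit closures
and invariant measures of the mapping class group (see Goldman's survey
\cite{Go3}). For compact $G$ the action on each component is ergodic
\cite{Go2,PX}, and for $\SU(2)$ a dense image implies a dense orbit \cite{PrX}.
For $\PSL(2,\RR)$, Goldman conjectured ergodicity on the non-maximal components;
see \cite{MW} and the recent papers \cite{Lin,Wan}. For larger non-compact
groups one cannot in general expect ergodicity on a whole component, because the
action is proper on the open set of Anosov representations \cite{GW}. Part of
the problem is therefore to find a natural region on which the action is
ergodic.

In this paper we show that the norm of the Higgs field defines such a region,
for every simple Lie group. Consider the irreducible representations of a given
topological type whose energy is less than $\eta g$ for some hyperbolic metric
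of injectivity radius at least $\delta$. Here $g$ is the genus and $\eta>0$
depends only on $G$ and $\delta$. Our main result says that for large $g$ the
mapping class group acts ergodically on this open set, and that \emph{every}
point of it with non-discrete image has a dense orbit. On the set of these
points, the symplectic measure is the only invariant Radon measure up to a
scalar. The remaining points form a closed null set, and each of them kills a
handle (see Theorem \ref{main}).

The general strategy is to find handles which a representation does not need.
It comes from the stable classification of homomorphisms to finite groups, due
to Livingston \cite{Liv} and Dunfield and Thurston \cite{DT}, and from the
theorem of Gelander and Minsky \cite{GM} on redundant representations of free
groups (see \cite{CDM} for compact targets). We first describe the action near a
representation with dense image which kills a handle. For this we combine the
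Solovay--Kitaev iteration \cite{DN} with the commutator estimates of Ghys
\cite{Gh} and Loray and Rebelo \cite{LR}; Rebelo and Roeder \cite{RR} have used
such estimates on cubic character varieties. The global argument then has three
steps. A bounded number of trivial handles removes every invariant except the
topological type. A Euclidean algorithm turns handles with small holonomy into
trivial ones, with constants that do not depend on the representation. Finally,
a bound on the energy produces handles with small holonomy, even on surfaces
with no short loops.

The last two sections contain applications. For $\PU(p,q)$, we check that the
region above is non-empty whenever the Toledo invariant is at most a fixed
fraction of the Milnor--Wood bound (see Theorem \ref{thm:upq}). We then remove
all conditions on genus and energy by passing to finite coverings. This gives an
analogue, for representations with dense image, of the Ehrenpreis conjecture
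proved by Kahn and Markovic \cite{KM} (see Theorem \ref{thm:covers}).

We treat only closed surfaces, and we make no attempt to estimate $\eta$ or the
required genus. A bound on the energy of order $g$ is best possible in general,
as Fuchsian representations show. We do not describe the action between the
region of small energy and the Anosov representations.

\section{Representations and systems of handles}\label{sec:reps}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental
group
$$
\pi_g=\langle a_1,b_1,\ldots,a_g,b_g \mid [a_1,b_1]\cdots[a_g,b_g]=1\rangle,
\qquad [a,b]=aba^{-1}b^{-1}.
$$
The following is in force throughout.

\begin{assumption}
$G$ is a connected real Lie group with trivial centre, whose Lie algebra $\g$ is
simple of dimension $d$. It may be compact or complex. We regard $G$ as a closed
subgroup of $\SL(\g)$.
\end{assumption}

Put $\cH_g=\Hom(\pi_g,G)$. Let $\cA_g$ be the group of automorphisms of $\pi_g$
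induced by orientation-preserving homeomorphisms. Its quotient by the inner
automorphisms is the mapping class group $\Mod_g$. The group
$\Gamma=\cA_g\times G$ acts on $\cH_g$ by composition and conjugation.

Commutators lift canonically to the universal cover $\tilde G$, so the product
of $h$ commutators is a map $\mu_h:G^{2h}\to\tilde G$. The \emph{topological
type} of $\rho\in\cH_g$ is $o(\rho)=\mu_g(\rho)\in\pi_1(G)$. It is locally
constant and $\Gamma$-invariant, and it is multiplied by the degree under a
finite covering.

We call $\rho$ \emph{irreducible} if it preserves no proper non-zero subspace of
$\g$. Zariski dense representations are irreducible. We call $\rho$ \emph{dense}
if its image is dense in $G$. Let $\cD_g\subset\cH_g^*$ be the sets of dense and
of irreducible representations. The second is clearly open. So is the first,
since the tuples generating a dense subgroup form an open subset of $G^n$, which
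is non-empty for $n\ge2$ (see \cite{BrG} and \cite[Section 3]{GM}). The Lie
algebra of the closure of the image is invariant, so \emph{an irreducible
representation is dense or has discrete image}.

\begin{lem}
$G$ acts freely and properly on $\cH_g^*$.
\end{lem}

\begin{proof}
Every $x\in G$ has a non-zero fixed vector in $\g$, since $\det(x-1)$ vanishes
on $\exp\g$. If $x$ centralises an irreducible representation, its fixed space
is invariant, and so $x=1$. Suppose that $\rho_n\to\rho\in\cH_g^*$ and that
$x_n\rho_nx_n^{-1}$ converges. Any limit of $x_n/\|x_n\|$ has $\rho$-invariant
kernel, hence is invertible. As $\det x_n=1$, the sequence $x_n$ is bounded.
\end{proof}

By Goldman \cite{Go1}, the product of commutators is a submersion at every tuple
with no non-zero fixed vector in $\g$. Thus $\cH_g^*$ and
$$
\cR_g=\cH_g^*/G
$$
are manifolds, with tangent spaces $Z^1(\pi_g,\g)$ and $H^1(\pi_g,\g)$. The cup
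product and the Killing form $\langle\,,\rangle$ define a $\Gamma$-invariant
two-form $\omega$ on $\cH_g^*$, whose kernel is the space $B^1$ of coboundaries.
It descends to a symplectic form on $\cR_g$. Integration against Haar measure
along the fibres identifies $\Mod_g$-invariant Radon measures on an invariant
open subset of $\cR_g$ with $\Gamma$-invariant ones on its preimage. We write
$m$ for the symplectic measure and for its lift.

For $\sigma\in\cH_{g-k}$, let $\sigma^{(k)}\in\cH_g$ be its extension which is
trivial on the last $k$ pairs of generators. If $\sigma\in\cH^*_{g-1}$, every
cocycle at $\sigma^{(1)}$ is pulled back from the wedge of a surface of genus
$g-1$ and a torus. It is therefore determined by its restriction $u'$ to
$\pi_{g-1}$ and by two arbitrary vectors $u(a_g),u(b_g)\in\g$, and
\begin{equation}\label{eq:omega}
\omega(u,v)=\omega(u',v')+\langle u(a_g),v(b_g)\rangle
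-\langle u(b_g),v(a_g)\rangle .
\end{equation}

Let $S_h$ be the oriented surface of genus $h$ with one boundary component and a
base point on the boundary. Its fundamental group is free on standard generators
$a_1,b_1,\ldots,a_h,b_h$. Let $\cB_h$ be the group of automorphisms of
$\pi_1(S_h)$ induced by homeomorphisms fixing the boundary pointwise. It acts on
$G^{2h}$. An element of $\cB_h$ applied to $h$ consecutive pairs of generators
of $\pi_g$, and extended by the identity on the others, belongs to $\cA_g$.

\begin{defn}
A \emph{system of $h$ handles} is the image in $\pi_g$ of the standard
generators under an orientation-preserving embedding $S_h\to\Sigma$, the base
points being joined by any path. A representation \emph{kills $h$ handles} if it
is trivial on such a system.
\end{defn}

Any subset of the pairs in a system is again a system. By the classification of
surfaces, $\cA_g$ acts transitively on systems of $h$ handles. In particular, a
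representation which kills $k$ handles lies in the orbit of some $\sigma^{(k)}$.
We shall use the following classical homeomorphisms.

\begin{lem}\label{lem:slide}
Let $1\le j\le h$, and let $w$ be a word in the $a_i,b_i$ with $i\ne j$. There
is an element of $\cB_h$ which fixes $b_j$ and which, modulo the normal closure
of $b_j$, sends $a_j$ to $wa_j$ and fixes the other generators.
\end{lem}

\begin{proof}
Cut $S_h$ along the curve $b_j$, and fill in the two new boundary circles, which
represent $b_j$ and $a_jb_ja_j^{-1}$, with discs. Drag the second disc around a
loop representing $w$, avoiding the first disc and the arc which joins it to the
base point. Then remove the discs and glue the circles together again.
\end{proof}

We call this element, and the map it induces on representations, the
\emph{slide} of the $j$-th handle along $w$. On a representation with
$\rho(b_j)=1$, its only effect is to replace $\rho(a_j)$ by $\rho(w)\rho(a_j)$.

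\section{Energy and the norm of the Higgs field}

Let $K\subset G$ be a maximal compact subgroup, and fix an invariant metric on
$G/K$. For a hyperbolic metric $X$ on $\Sigma$, the \emph{energy} $E_X(\rho)$ is
the infimum of $\frac12\int_X|df|^2$ over all smooth $\rho$-equivariant maps
$f:\tilde X\to G/K$. It is upper semicontinuous in $\rho$. If $\rho$ is
irreducible, the infimum is attained by a harmonic map \cite{Co}. It is then a
fixed positive multiple of $\|\Phi\|_{L^2}^2$, where $\Phi$ is the Higgs field
of the corresponding Higgs bundle.

\begin{defn}
For $c\in\pi_1(G)$ and $\delta,\eta>0$, let $\cL_g(c;\delta,\eta)\subset\cR_g$
be the set of classes of type $c$ such that $E_X(\rho)<\eta g$ for some
hyperbolic metric $X$ of injectivity radius at least $\delta$.
\end{defn}

This set is open and $\Mod_g$-invariant. We can now state the main theorem.
Sections \ref{sec:limits} to \ref{sec:graph} supply the results quoted in its
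proof.

\begin{thm}\label{main}
For every $\delta>0$ there are $\eta>0$ and $g_0$, depending only on $G$ and
$\delta$, such that the following holds for all $g\ge g_0$ and all
$c\in\pi_1(G)$. Write $\cL=\cL_g(c;\delta,\eta)$.
\begin{itemize}
\item[(i)] Every representation in $\cL$ with discrete image kills a handle.
These representations form a closed subset of $\cL$ of measure zero.
\item[(ii)] The $\Mod_g$-orbit of every other point of $\cL$ is dense in $\cL$.
\item[(iii)] On the set of these other points, every invariant Radon measure is
a multiple of the symplectic measure.
\end{itemize}
In particular, $\Mod_g$ acts ergodically on $\cL$.
\end{thm}

\begin{proof}
Take $\eta$ and $g_0$ from Theorem \ref{thm:energy}, which gives the first
assertion of (i). The irreducible representations killing a handle lie in
countably many translates of the submanifold
$\{\sigma^{(1)}:\sigma\in\cH^*_{g-1}\}$, which has codimension $2d$. Since
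$\cD_g$ is open, (i) follows.

By the same theorem, the remaining part $\cL'$ of $\cL$ lies in $\cP_g(c)/G$,
where $\cP_g(c)$ is the open invariant set defined after Theorem
\ref{thm:stable}. By Theorem \ref{thm:local}, every orbit in $\cP_g(c)$ is dense
in it, and its invariant Radon measures are the multiples of $m$. As $\cL'$ is
open and invariant, it is empty or equal to $\cP_g(c)/G$. It is dense in $\cL$
by (i). This proves (ii) and (iii). Ergodicity follows by applying (iii) to the
restriction of $m$ to an invariant Borel set.
\end{proof}

\section{Limits of mapping classes}\label{sec:limits}

Let $G^\CC$ be the adjoint group of $\g\otimes\CC$. The variety
$\cH_g^\CC=\Hom(\pi_g,G^\CC)$ is smooth along $\cH_g^*$, which is open in its
real locus, and $\Gamma$ acts on it by holomorphic automorphisms. All charts of
$\cH_g^\CC$ will be holomorphic and compatible with the real structure. In a
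chart we use the maximum norm, and $B_r$ denotes the open polydisc of radius
$r$.

\begin{defn}
A \emph{limit map} is a biholomorphism between open subsets of the smooth locus
of $\cH_g^\CC$ which is a locally uniform limit of elements of $\Gamma$.
\end{defn}

Compositions and inverses of limit maps are limit maps. So is any biholomorphism
which is a locally uniform limit of limit maps. By the Cauchy estimates,
derivatives also converge, and hence limit maps preserve $\omega$.

Fix a chart containing $B_2$. For $f\in\Gamma$ and $r\le1$, write
$\|f\|_r\le\eps$ if $f$ and $f^{-1}$ map $B_r$ into the chart and move each of
its points by at most $\eps$.

\begin{lem}\label{lem:est}
Let $0<s<r\le1$.
\begin{itemize}
\item[(a)] If $\|f_i\|_r\le\eps_i$ and $\sum\eps_i\le s$, then
$\|f_1\cdots f_k\|_{r-s}\le\sum\eps_i$.
\item[(b)] If $\|f_1\|_r,\|f_2\|_r\le\eps\le s/8$, then
$\|[f_1,f_2]\|_{r-s}\le4\eps^2/s$.
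\end{itemize}
\end{lem}

\begin{proof}
Part (a) is the triangle inequality. Part (b) is the estimate of \cite{Gh,LR}.
Put $u_i=f_i-\mathrm{id}$, take $z\in B_{r-s}$, and let
$x=f_1^{-1}f_2^{-1}z$. Then
$$
[f_1,f_2]z-z=\big(u_1(f_2x)-u_1(x)\big)-\big(u_2(f_1x)-u_2(x)\big).
$$
The points $x,f_1x,f_2x$ lie in $B_{r-s/2}$, where $\|du_i\|\le2\eps/s$. This
gives the bound, and the inverse $[f_2,f_1]$ is treated in the same way.
\end{proof}

Fix a basis $e_1,\ldots,e_d$ of $\g$, with its maximum norm. Given
$\vartheta>0$, we call $(x_1,\ldots,x_d)\in G^d$ a \emph{frame of size $t$} if
$|t^{-1}\log x_i-e_i|<\vartheta$ for all $i$.

\begin{lem}\label{lem:frame}
One can choose $\vartheta\le1/(2d)$ and $N,L\ge1$ so that, for all small $t$,
every frame $(x_i)$ of size $t$ gives rise to a frame of size $Nt^2$, each
member of which is a product of at most $L$ commutators $[x_i,x_j]$.
\end{lem}

\begin{proof}
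We have $Y_{ij}=t^{-2}\log[x_i,x_j]=[e_i,e_j]+O(\vartheta+t)$. Since
$[\g,\g]=\g$, for small $\vartheta$ and $t$ there is a constant $C\ge1$ such
that $\sum|Y_{ij}|\le C$ and each $e_k$ is a linear combination of the $Y_{ij}$
whose coefficients have total absolute value at most $C$. Fix $N>2C/\vartheta$.
Rounding towards zero the coefficients of $Ne_k$, we get integers $n_{ij}$ with
$\sum|n_{ij}|\le L=CN$ and $|\sum n_{ij}Y_{ij}-Ne_k|\le C$. By the
Campbell--Hausdorff formula, the logarithm of $\prod[x_i,x_j]^{n_{ij}}$ is
within $Ct^2+O(t^4)$ of $Nt^2e_k$.
\end{proof}

Now let $\sigma\in\cD_{g-1}$ and $\rho_0=\sigma^{(1)}$. By the description of
cocycles in Section \ref{sec:reps}, there is a chart $(\alpha,\beta,y)$ centred
at $\rho_0$ in which $\alpha=\log\rho(a_g)$ and $\beta=\log\rho(b_g)$. Here $y$
is a function of the other generators which extends a chart of $\cH_{g-1}^\CC$
at $\sigma$.

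\begin{prop}\label{prop:SK}
There are $r,C>0$ such that, for every small $\xi\in\g$, some limit map
$\ell_\xi$ defined on $B_r$ satisfies
$$
\ell_\xi(0)=(\xi,0,0),\qquad \sup_{B_r}|\ell_\xi-\mathrm{id}|\le C|\xi|^{3/4}.
$$
\end{prop}

\begin{proof}
Rescaling the coordinates only changes $r$ and $C$. Choosing the $e_i$ short and
rescaling $y$, we may assume that the chart contains $B_2$. The group generated
by the slides of the last handle acts on the set of representations
$(\sigma,A,1)$, $A\in G^\CC$, by left translations $A\mapsto\Theta(f)A$. This
defines a homomorphism $\Theta$ onto the dense subgroup $\sigma(\pi_{g-1})$.

For small $t_0$, choose slides $f_1,\ldots,f_d$ whose images under $\Theta$ form
a frame of size $t_0$. Each $f_i^{\pm1}$ preserves the function $\beta$, and
preserves $y$ along $\{\beta=0\}$. On the compact set
$\{|\alpha|\le1,\ \beta=0,\ y=0\}$ it changes $\alpha$ by at most $C_0t_0/2$,
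where $C_0$ is independent of $t_0$ and of the slides. Fix $t_0$ so small that
\begin{equation}\label{eq:t0}
64LC_0t_0\le(Nt_0)^{7/8}<1 ,
\end{equation}
and then fix the $f_i$. Replace $(\beta,y)$ by $(\beta/s^2,y/s)$. As $s\to0$,
each $f_i^{\pm1}$ converges uniformly on the new polydisc $B_1$ to the map which
applies the left translation to $\alpha$ and fixes the other coordinates. For a
small fixed $s$ we thus have $\|f_i\|_1\le\eps_0=C_0t_0$.

Apply Lemma \ref{lem:frame} repeatedly. We obtain elements
$f_{n,1},\ldots,f_{n,d}$ whose images form frames of size $t_n$, where
$Nt_n=(Nt_0)^{2^n}$. Put $s_n=2^{-n-3}$ and $\eps_{n+1}=4L\eps_n^2/s_n$. The
numbers $\lambda_n=2^{n+6}L\eps_n$ satisfy $\lambda_{n+1}=\lambda_n^2$, so
\eqref{eq:t0} gives $\lambda_n\le(Nt_n)^{7/8}<1$. In particular
$\eps_n\le s_n/8$. Hence Lemma \ref{lem:est} applies at each step, with a loss
of $2s_n$ in the radius, and
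$$
\|f_{n,i}\|_{1/2}\le\eps_n\le(Nt_n)^{7/8}.
$$

Let $\xi\neq0$ be small, put $t=|\xi|$, and take the least $n$ with
$t_n\le t/(8d)$. Then $t_n=Nt_{n-1}^2\ge t^2/(64d^2)$. The coordinates of $\xi$
in the basis $\log\Theta(f_{n,i})$ have absolute value at most $2t/t_n$. Round
them towards zero to integers $k_i$, and put $f=\prod_if_{n,i}^{k_i}$. Rounding
causes an error of at most $2dt_n\le t/4$, and the Campbell--Hausdorff error is
$O(t^2)$. Therefore
$$
e^\xi=e^{\xi'}\Theta(f),\qquad|\xi'|\le t/2,\qquad
\|f\|_{3/8}=O(t\,t_n^{-1/8})=O(t^{3/4}).
$$
Repeat this with $\xi'$, and so on. The successive compositions converge
uniformly on $B_{1/4}$ to a map within $O(t^{3/4})$ of the identity, which sends
$\rho_0$ to $(\sigma,e^\xi,1)$. For small $t$ it is an embedding on $B_{1/8}$.
\end{proof}

\section{Open classes}

For $\rho,\rho'\in\cD_g$, write $\rho\sim\rho'$ if some limit map sends $\rho$
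to $\rho'$. This is an equivalence relation. Its classes are $\Gamma$-invariant,
and each class lies in the orbit closure of any of its points. A class with an
interior point is open.

\begin{defn}
A real tangent vector $v$ at $\rho\in\cD_g$ is \emph{attainable} if, in a chart
centred at $\rho$, there are limit maps $\ell_t$ on a fixed polydisc, for small
$t\in\RR$, with $\sup|\ell_t-\mathrm{id}|=O(|t|^{3/4})$ and $\ell_t(0)=tv+o(t)$.
We denote the set of attainable vectors by $V_\rho$.
\end{defn}

The choice of chart is immaterial. Conjugating by a limit map $\ell$ shows that
$d\ell(V_\rho)=V_{\ell(\rho)}$, and the action of $G$ shows that
$B^1\subset V_\rho$.

\begin{lem}\label{lem:open}
$V_\rho$ is a vector subspace. If it is the whole tangent space, the class of
$\rho$ is open.
\end{lem}

\begin{proof}
By the Cauchy estimates, on a smaller polydisc we have
$$
\ell_t(z)=z+tv+o(t)+O(|t|^{3/4}|z|).
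$$
So composition of families adds the corresponding vectors. Suppose that all the
coordinate vectors are attainable. For a small real point $z$, compose the
corresponding maps, taking as parameters the coordinates of $-z$. This gives a
limit map on a fixed polydisc which is $O(|z|^{3/4})$-close to the identity and
sends $z$ to a point of norm at most $|z|/2$. Repeat with this point, and so on.
On a smaller fixed polydisc the compositions converge to a limit map which sends
$z$ to $0$.
\end{proof}

\begin{prop}\label{prop:span}
If $\sigma\in\cD_{g-1}$, every tangent vector at $\rho_0=\sigma^{(1)}$ is
attainable.
\end{prop}

\begin{proof}
By Proposition \ref{prop:SK}, $V=V_{\rho_0}$ contains the vectors $(\xi,0,0)$.
The Dehn twist $b_g\mapsto b_ga_g$ fixes $\rho_0$ and sends them to
$(\xi,\xi,0)$, so $V$ also contains $(0,\xi,0)$. By \eqref{eq:omega}, every
cocycle in the $\omega$-orthogonal $V^\perp$ vanishes on $a_g$ and $b_g$.

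Let $v\in V^\perp$. We claim that $v(w_n)\to0$ whenever $w_n\in\pi_{g-1}$ and
$\sigma(w_n)\to1$. Let $f_n$ be the slide along $w_n$, and put $v_n=df_n(v)$.
Since $v$ is tangent to $\{\alpha=\beta=0\}$, Lemma \ref{lem:slide} shows that
$v_n$ has the same $y$-component as $v$, and that $v_n(b_g)=0$ and
$v_n(a_g)=v(w_n)$. Proposition \ref{prop:SK} provides limit maps $\ell_n$ with
$\ell_n(\rho_0)=f_n(\rho_0)$, whose derivatives at $\rho_0$ tend to the identity
in our chart. The vector $(d\ell_n)^{-1}v_n$ belongs to $V^\perp$, so its
$\alpha$-component vanishes. Hence
$$
|v(w_n)|\le o(1)\,\big(|v(w_n)|+|v|\big),
$$
which proves the claim.

It follows that the homomorphism $w\mapsto(v(w),\sigma(w))\in\g\rtimes G$
factors through a continuous homomorphism on the dense subgroup
$\sigma(\pi_{g-1})$. This extends to $G$, and defines a smooth cocycle $G\to\g$.
Since $G$ is connected and $H^1(\g,\g)=0$ by Whitehead's lemma, this cocycle is
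a coboundary. As $v$ vanishes on $a_g$ and $b_g$, we get $v\in B^1$. Thus
$V^\perp=\ker\omega\subset V$, and so $V$ is the whole tangent space.
\end{proof}

\begin{thm}\label{thm:local}
For $\sigma\in\cD_{g-1}$, the class $\cP$ of $\sigma^{(1)}$ is open, and depends
only on the connected component of $\sigma$ in $\cD_{g-1}$. Moreover:
\begin{itemize}
\item[(i)] Every $\Gamma$-orbit in $\cP$ is dense in $\cP$, and every orbit
whose closure meets $\cP$ is contained in $\cP$.
\item[(ii)] Every $\Gamma$-invariant Radon measure on $\cP$ is a multiple of
$m$.
\end{itemize}
\end{thm}

\begin{proof}
Openness follows from Lemma \ref{lem:open} and Proposition \ref{prop:span}. It
implies that $\cP$ is a locally constant function of $\sigma$, and (i) is clear.

Let $\nu$ be an invariant Radon measure on $\cP$. By the Lebesgue
differentiation theorem there are $\rho\in\cP$ and $\lambda\ge0$ such that
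\begin{equation}\label{eq:density}
|\nu-\lambda m|(B(\rho,r))=o\big(m(B(\rho,r))\big)\qquad(r\to0).
\end{equation}
Limit maps preserve $\nu$ and $m$, as one sees by integrating continuous
functions of compact support. They are locally bi-Lipschitz and act transitively
on $\cP$. Hence \eqref{eq:density} holds at every point of $\cP$, with the same
$\lambda$. By the Vitali covering lemma, $\nu=\lambda m$.
\end{proof}

\section{Stable classification by the topological type}

We now show that the class of $\sigma^{(k)}$ depends only on $o(\sigma)$, for
some $k$ which is independent of the genus. The following lemma is needed when
$G$ is of Hermitian type.

\begin{lem}\label{lem:level}
Let $q:\tilde G\to\RR$ be a non-zero homogeneous quasimorphism. There is a
constant $C$, independent of $h$, such that any $x,x'\in G^{2h}$ with
$\mu_h(x)=\mu_h(x')=z$ are joined by a path on which $|q\circ\mu_h-q(z)|\le C$.
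\end{lem}

\begin{proof}
The constants implied by $O(1)$ will depend only on $q$. Since $q$ is bounded on
commutators, an arbitrary change in one pair of coordinates changes
$q\circ\mu_h$ by $O(1)$. The numbers $M_j=\sup q\circ\mu_j$ are finite and
satisfy $M_{i+j}=M_i+M_j+O(1)$. Hence $M_j=\lambda j+O(1)$, and $\lambda>0$
because $\tilde G$ is perfect and $q$ is unbounded. The image of $\mu_j$ is
closed under inversion, so $\inf q\circ\mu_j=-M_j$.

Choose $x^\pm\in G^{2h}$ with $\pm q(\mu_h(x^\pm))\ge M_h-1$. For $|i|\le h$,
let $R_i$ consist of the first $|i|$ pairs of $x^+$ or of $x^-$, according to
the sign of $i$. The remaining pairs contribute at most $M_{h-|i|}$ in absolute
value, and so $q(\mu_{|i|}(R_i))=\lambda i+O(1)$.

Let $p_j$ be the value of $q\circ\mu_j$ on the first $j$ pairs of $x$. Choose
integers $i_j\in[-j,j]$ with $\lambda i_j=p_j+O(1)$; then $i_{j+1}-i_j=O(1)$.
Let $x^j$ be obtained from $x$ by replacing its first $j$ pairs by $R_{i_j}$
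followed by trivial pairs. Then $x^0=x$ and $q(\mu_h(x^j))=q(z)+O(1)$, while
$x^j$ and $x^{j+1}$ differ in $O(1)$ pairs. Do the same for $x'$. The two final
tuples also differ in $O(1)$ pairs, because $p_h=q(z)$ in both cases. Join
successive tuples by moving only the pairs in which they differ.
\end{proof}

\begin{prop}\label{prop:connected}
There is an integer $k$, depending only on $G$, such that for every $h$ and all
$\sigma_0,\sigma_1\in\cH_h$ of the same topological type, $\sigma_0^{(k)}$ and
$\sigma_1^{(k)}$ lie in the same connected component of $\cH_{h+k}$.
\end{prop}

\begin{proof}
The Iwasawa decomposition gives a diffeomorphism
$Z\times K_1\times A\times N\to\tilde G$. Here $K_1$ is compact, connected and
simply connected, and $Z$ is $\RR$ in the Hermitian case and trivial otherwise.
We use four standard facts about commutators.
\begin{itemize}
\item The commutator map $K_1^2\to K_1$ is onto \cite{Gt} and has connected
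fibres \cite[Theorem 7.2]{AMM}.
\item If $w$ represents a Coxeter element of the restricted Weyl group, then
$a\mapsto[w,a]$ is an automorphism of $A$.
\item If $a_*\in A$ is regular, then $n\mapsto[a_*,n]$ is a diffeomorphism of
$N$.
\item If $x,y$ generate a dense subgroup of $G$, then $\mu_1$ is a submersion at
$(x,y)$. So $\mu_2$ has a continuous section near $1\in\tilde G$, with value
$(x,y,y,x)$ at $1$.
\end{itemize}

Let $z$ be the common type. Choose a path $\sigma_t$ in $G^{2h}$ from $\sigma_0$
to $\sigma_1$, and write
$$
\mu_h(\sigma_t)^{-1}z=\zeta_t\,u_t\,a_t\,n_t\in ZK_1AN .
$$
We can arrange that $\zeta_t$ stays in a compact set depending only on $G$.
Indeed, in the Hermitian case $\tilde G$ carries a non-zero continuous
homogeneous quasimorphism $q$ \cite{BIW}. It is bounded on $K_1$, $A$ and $N$,
which consist of commutators. It therefore restricts to a non-zero linear
function on $Z$, and we take the path from Lemma \ref{lem:level}.

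For a fixed integer $M$, the element $\zeta_t^{1/M}$ now lies in the domain of
the section above. So $\zeta_t$ is a product of $2M$ commutators whose entries
are continuous in $t$. Likewise $a_t$ and $n_t$ are single commutators with
continuous entries. The set of $(t,u,u')\in[0,1]\times K_1^2$ with $[u,u']=u_t$
is compact and maps onto $[0,1]$ with connected fibres, so it is connected.
Appending these $k=2M+3$ pairs to $\sigma_t$, we obtain a connected subset of
$\cH_{h+k}$. For $i=0,1$ it contains $\sigma_i$ followed by $M$ copies of
$(x,y,y,x)$ and by $(1,1),(w,1),(a_*,1)$. Moving $x,y,w,a_*$ to $1$ joins this
point to $\sigma_i^{(k)}$ inside $\cH_{h+k}$.
\end{proof}

\begin{thm}\label{thm:stable}
There is an integer $k_0$, depending only on $G$, such that any two dense
representations of $\pi_g$ which kill $k_0$ handles and have the same
topological type lie in the same open class.
\end{thm}

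\begin{proof}
Put $k_0=k+3$. We may assume that the representations are $\sigma_0^{(k_0)}$ and
$\sigma_1^{(k_0)}$. Let $W$ be the component of $\cH_{g-3}$ containing both
$\sigma_i^{(k)}$, and let $x,y$ generate a dense subgroup of $G$. The union of
the three sets
$$
W\times\{(x,1,y,1)\},\qquad
\{(\sigma_i^{(k)},u,1,u',1):u,u'\in G\}\quad(i=0,1)
$$
is a connected subset of $\cD_{g-1}$ containing both $\sigma_i^{(k+2)}$. Now
apply Theorem \ref{thm:local}.
\end{proof}

We denote this class by $\cP_g(c)$, where $c$ is the type. If there are no such
representations of type $c$, we put $\cP_g(c)=\emptyset$.

\section{Handles with small holonomy}

Theorem \ref{thm:local} gives no control of the size of $\cP$ near
$\sigma^{(1)}$ as $\sigma$ varies. In this section we obtain a criterion for
belonging to $\cP_g(c)$ which is uniform in the representation. It rests on the
following Euclidean algorithm, in which density plays no role.

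\begin{prop}\label{prop:euclid}
For every $k$ there are an integer $n$ and an open neighbourhood $U$ of $1$ in
$G$ such that the closure of the $\cB_n$-orbit of any point of $U^{2n}$ contains
a tuple with $k$ pairs equal to $(1,1)$.
\end{prop}

\begin{proof}
Let $N_1$ be the largest cardinality of a $\frac14$-separated subset of the ball
of radius $3$ in $\g$, and put $n=k+3N_1$. Call an ordered pair $(u,v)$ of
vectors \emph{aligned} if $0<|v|\le|u|$ and $\big|u/|u|-v/|v|\big|\le\frac12$.
Then
\begin{equation}\label{eq:aligned}
|u-v|\le|u|-|v|/2 .
\end{equation}
Any family of more than $N_1$ non-zero vectors contains an aligned pair.

We use logarithmic coordinates $(\alpha_1,\beta_1,\ldots,\alpha_n,\beta_n)$ on
$G^{2n}$. For $i\ne j$, let $T_{ij}^\pm$ be the slide of the $j$-th handle along
$a_i^{\pm1}$. It preserves the intersection form. Hence in homology it sends
$b_i$ to $b_i\mp b_j$ and $a_j$ to $a_j\pm a_i$ plus a multiple of $b_j$, and it
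fixes the other generators. This gives its derivative at the origin. Moreover,
the change in each coordinate other than $\alpha_j$ vanishes identically on
$\{\beta_j=0\}$. So there is $C\ge1$ such that, if $r$ is small and all the
coordinates have norm at most $3r$, then $T_{ij}^\pm$ has the following effect:
\begin{itemize}
\item $\alpha_j$ becomes $\alpha_j\pm\alpha_i$, with error at most
$C(r^2+|\beta_j|)$;
\item $\beta_i$ becomes $\beta_i\mp\beta_j$, with error at most $Cr|\beta_j|$;
\item $\beta_j$ is unchanged, and the other coordinates change by at most
$Cr|\beta_j|$.
\end{itemize}
Fix a small $r$ with $nCr\le1/100$, and then $\eps$ with $nC\eps\le r/1000$. Let
$U=\exp\{|\xi|<\eps\}$.

At each stage the indices are divided into \emph{active} and \emph{frozen} ones;
initially all are active. One step of the algorithm is as follows. Among the
pairs of active indices $i\ne j$ with $(\beta_i,\beta_j)$ aligned, choose one
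with $|\beta_j|$ maximal, and apply $T^+_{ij}$. If $\alpha_j$ is now within
$r/2$ of $\alpha_l$ for a frozen index $l$, apply $T^-_{lj}$. Otherwise freeze
$j$.

We claim that between steps $|\alpha_j|\le r$ for active $j$, and that all the
coordinates always have norm at most $3r$. As long as this holds,
\eqref{eq:aligned} shows that a step decreases the sum of the norms of the
active $\beta$'s by at least
$$
|\beta_j|/2-2nCr|\beta_j|\ge|\beta_j|/4 .
$$
So the numbers $|\beta_j|$ used in all the steps have sum at most $4n\eps$. In
one step, each coordinate other than $\alpha_j$ moves by at most $2|\beta_j|$.
The total drift of this kind is thus at most $8n\eps\le r/100$. The coordinate
$\alpha_j$ has norm at most $2r+r/50$ after $T^+_{ij}$, and at most $r/2+r/50$
after $T^-_{lj}$. The claim follows by induction. The frozen $\alpha$'s remain
$r/4$-separated, so at most $N_1$ indices are ever frozen.

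If the algorithm stops, at most $N_1$ active $\beta$'s are non-zero. If it does
not stop, the $\beta$'s converge, and the numbers $|\beta_j|$ used in the steps
tend to zero. Since these were chosen maximal, at most $N_1$ active $\beta$'s
have a non-zero limit. In both cases the orbit closure contains a point, with
all coordinates of norm at most $3r$, such that $\beta_j=0$ for $j$ in a set $J$
of $k+N_1$ indices.

For $i,j\in J$, the only effect of $T^-_{ij}$ on such a point is to replace
$\alpha_j$ by
$$
\log(e^{-\alpha_i}e^{\alpha_j})=\alpha_j-\alpha_i+O(|\alpha_i||\alpha_j|).
$$
If $(\alpha_j,\alpha_i)$ is aligned, this decreases $|\alpha_j|$ by at least
$|\alpha_i|/4$, since $r$ is small. Apply such moves repeatedly, always with
$|\alpha_i|$ maximal. As before, in the limit at most $N_1$ of the $\alpha_j$,
$j\in J$, are non-zero.
\end{proof}

\begin{thm}\label{thm:small}
There are an integer $n_0$ and an open neighbourhood $U$ of $1$ in $G$,
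depending only on $G$, with the following property. Suppose that $\rho\in\cH_g$
maps a system of $n_0$ handles into $U$.
\begin{itemize}
\item[(i)] If $\rho$ has discrete image, it kills $k_0$ handles.
\item[(ii)] If $\rho$ is dense, then $\rho\in\cP_g(o(\rho))$.
\end{itemize}
\end{thm}

\begin{proof}
Take $n$ and $U$ from Proposition \ref{prop:euclid} for $k=k_0$, and put
$n_0=n(d^2+2)$. We may assume that the system consists of the first $n_0$ pairs
of generators. Divide them into $d^2+2$ blocks of $n$ consecutive pairs.

Suppose that the image of some block generates a discrete group. Its
$\cB_n$-orbit is then closed, so $\rho$ itself kills $k_0$ handles. This proves
(i), and it proves (ii) in this case.

Suppose now that $\rho$ is dense and that no block generates a discrete group.
The subalgebra of $\End(\g)$ generated by the image of $\rho$ has dimension at
most $d^2$. It is therefore generated by the images of the generators outside
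the system, together with at most $d^2$ blocks. Apply Proposition
\ref{prop:euclid} to one of the other blocks, leaving all the remaining
generators fixed. We obtain a representation $\rho'$ in the orbit closure of
$\rho$ which kills $k_0$ handles. It is irreducible and its image is not
discrete, so it is dense. Thus $\rho'\in\cP_g(o(\rho))$, and Theorem
\ref{thm:local}(i) gives the result.
\end{proof}

\section{Handles with holonomy of polynomial size}

To produce handles with small holonomy, we show that equal handles can be made
to cancel. The phenomenon is the one behind Culler's expression of $[a,b]^3$ as
a product of two commutators \cite{Cu}.

\begin{lem}\label{lem:equal}
Let $F$ be the free group on $a,b$, and let $\psi_h:\pi_1(S_h)\to F$ send every
$a_i$ to $a$ and every $b_i$ to $b$. For each $n$ there is $\phi\in\cB_{3n+1}$
such that $\psi_{3n+1}\circ\phi$ is trivial on $n$ of the standard pairs.
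\end{lem}

\begin{proof}
We first find a non-separating simple closed curve in the kernel of $\psi_3$.
Mark two points in $S_1$, and take geometric generators $(A,B,t,t')$ for their
complement, with boundary word $[A,B]tt'$. Let $s_1=(12)$, $s_2=(23)$ and
$s_3=(13)$. Consider the triple branched covering with monodromy
$(1,1,s_1,s_2)$. It consists of a disc, lying over a disc which contains the
marked points, to which three copies of $S_1$ are attached. So it is $S_3$, and
the covering map induces $\psi_3$.

The following changes of generators are induced by homeomorphisms. They are a
Dehn twist, a quarter turn of the handle, and a half twist:
\begin{align*}
\mathrm{I}&:\ (A,B,t,t')\mapsto(A,\gamma B,\gamma t\gamma^{-1},t'),
\qquad\gamma=BA^{-1}B^{-1}t,\\
\mathrm{II}&:\ (A,B,t,t')\mapsto(ABA^{-1},A^{-1},t,t'),\\
\mathrm{III}&:\ (A,B,t,t')\mapsto(A,B,t',t'^{-1}tt').
\end{align*}
Applying I, II, III, I in turn, the monodromy becomes
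$$
(1,s_1,s_1,s_2),\quad(s_1,1,s_1,s_2),\quad(s_1,1,s_2,s_3),\quad
(s_1,s_1s_2,s_3,s_3).
$$
In the last system the two branch points have the same monodromy. The preimage
of the arc joining them thus contains a simple closed curve, which lies in the
kernel of $\psi_3$. The covering is connected over the complement of the arc,
since $s_1$ and $s_1s_2$ act transitively. So the curve is non-separating.

It follows that $\psi_3$ is $\cB_3$-equivalent to a homomorphism which kills
$b_3$. Apply this to $n$ consecutive blocks of three handles of $S_{3n+1}$. The
last handle maps onto $F$. Slides along words in the last handle therefore make
trivial the $n$ pairs whose second member has been killed.
\end{proof}

From now on $\|\cdot\|$ is the operator norm for a $K$-invariant inner product
on $\g$.

\begin{prop}\label{prop:poly}
There are $\kappa>0$ and $h_0\ge2$, depending only on $G$, with the following
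property. If $\|\rho(x)^{\pm1}\|\le h^\kappa$ for all $x$ in a system of
$h\ge h_0$ handles, then $\rho$ maps some system of $n_0$ handles into $U$.
\end{prop}

\begin{proof}
Take $\phi$ from Lemma \ref{lem:equal} for $n=n_0$, and let $L$ bound the
lengths of the words $\phi(a_i),\phi(b_i)$. Put $\kappa_1=1/(8d^2)$ and
$\kappa=\kappa_1/(2L+2)$. The ball of radius $h^\kappa$ in $\End(\g)^2$ is
covered by $O(h^{2d^2(\kappa+\kappa_1)})=O(h^{1/2})$ sets of diameter
$h^{-\kappa_1}$. So for large $h$ there are $3n_0+1$ handles in the system whose
images are within $h^{-\kappa_1}$ of each other.

They form a system, to which we apply $\phi$. We obtain a system of $n_0$
handles, given by words of length at most $L$ whose values would be $1$ if the
$3n_0+1$ images were exactly equal. Their values are therefore within
$Lh^{(L+1)\kappa-\kappa_1}=Lh^{-\kappa_1/2}$ of $1$.
\end{proof}

Together with Theorems \ref{thm:small} and \ref{thm:local}, this has a
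consequence which does not involve a metric on the surface.

\begin{cor}
Let $g\ge h_0$, and let $\rho,\rho'$ be dense representations of $\pi_g$ which
send the standard generators and their inverses to elements of norm at most
$g^\kappa$. Then $[\rho']$ lies in the closure of the $\Mod_g$-orbit of $[\rho]$
if and only if $o(\rho)=o(\rho')$. \qed
\end{cor}

\section{Short handles in a triangulated surface}\label{sec:graph}

It remains to derive the hypothesis of Proposition \ref{prop:poly} from a bound
on the energy. By the \emph{genus} of a graph embedded in $\Sigma$ we mean the
total genus of a regular neighbourhood. Deleting an edge lowers it by at most
one. We begin with a ball-growing lemma which goes back to Awerbuch \cite{Aw}.

\begin{lem}\label{lem:balls}
Let $\theta>0$ and $R(e)=1+\log e/\log(1+\theta)$. From any finite graph one can
delete a proportion at most $\theta$ of the edges, so that each remaining
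component with $e\ge1$ edges has radius at most $R(e)$.
\end{lem}

\begin{proof}
Choose a vertex which is not isolated, and let $e_j$ be the number of edges in
the subgraph induced by the ball of radius $j$ around it. Take the least $j\ge1$
with $e_{j+1}\le(1+\theta)e_j$. Then $j\le R(e_j)$, and at most $\theta e_j$
edges leave this ball. Delete them, set the ball aside, and repeat.
\end{proof}

\begin{prop}\label{prop:graph}
For every $C\ge1$ there are $\theta,A>0$ and $g_0$ with the following property.
Let $g\ge g_0$, and consider a triangulation of $\Sigma$ with at most $Cg$ edges
and valences at most $C$, in which at most $\theta g$ edges are declared bad.
Then, for some $h\ge h_0$, there is a system of $h$ handles represented by loops
at a vertex which have at most $A\log h$ edges, none of them bad.
\end{prop}

\begin{proof}
Put $M=2Ch_0$, $\theta=1/(100CM)$ and $g_0=10M$. Delete the bad edges, and then
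apply Lemma \ref{lem:balls}. In all, at most $2C\theta g$ edges are deleted. So
there are at most $2C\theta g+1$ components, and their total genus is at least
$g-2C\theta g$. The components with fewer than $M$ edges have total genus at
most $M(2C\theta g+1)$. The others thus have total genus at least $g/2$. Hence
some component $Y$, with $e\ge M$ edges, has genus at least $e/(2C)\ge h_0$. Its
radius is at most $R=R(e)$.

There are only finitely many ribbon graphs with a given number of edges. So if
$e$ is below any fixed bound, the conclusion holds with $h=h_0$ and a suitable
$A$. We may therefore assume that $e$ is large in terms of $C$ and $h_0$.

Consider a subgraph of $Y$ of genus greater than $\theta e$. By Lemma
\ref{lem:balls} it contains a connected subgraph of positive genus and radius at
most $R$. Contracting a spanning tree of depth at most $R$, we get a graph with
one vertex and positive genus, which must have two interlaced loops. These two
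edges and their paths to the root form a connected subgraph $Q$, with at most
$4R+2$ edges, whose regular neighbourhood is a one-holed torus. Deleting all
edges which meet $Q$ lowers the genus by at most $C(4R+2)$. Since
$\theta\le1/(4C)$, repeating this in $Y$ produces pairwise disjoint subgraphs
$Q_1,\ldots,Q_l$ of this kind, with
$$
l\ge\frac{e}{4C^2(4R+2)} .
$$

Fix a spanning tree of $Y$ of depth at most $R$. For each $i$ choose a path in
it from the root to $Q_i$ which meets $Q_i$ only at its end. Say that $i$ and
$j$ conflict if the path to one of $Q_i,Q_j$ meets the other. There are at most
$l(R+1)$ conflicts. By Tur\'an's theorem there is a set of $h\ge l/(2R+3)$
indices with no conflict. As $e$ is large, $h\ge\max\{h_0,\sqrt e\}$.

The corresponding paths form a tree, and the chosen $Q_i$ are attached to it at
distinct leaves. A regular neighbourhood of the union is a disc with $h$
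one-holed tori attached by bands. After a spanning tree of $Q_i$ is contracted,
its two loops, suitably ordered and oriented, are standard generators of the
$i$-th torus. This gives a system of $h$ handles, represented by loops with at
most $10R+4$ edges. Since $\log e\le2\log h$, this is at most $A\log h$ for a
suitable $A$.
\end{proof}

\begin{thm}\label{thm:energy}
For every $\delta>0$ there are $\eta>0$ and $g_0$ with the following property.
Let $X$ have genus $g\ge g_0$ and injectivity radius at least $\delta$, and let
$\rho\in\cH_g^*$ satisfy $E_X(\rho)<\eta g$. Then either $\rho$ has discrete
image and kills $k_0$ handles, or $\rho\in\cP_g(o(\rho))$.
\end{thm}

\begin{proof}
We may assume that $\delta\le1$. Take a Delaunay triangulation for a maximal
$\delta/10$-separated subset of $X$. Its edges have length at most $1$, and it
satisfies the bounds of Proposition \ref{prop:graph} for some $C=C(\delta)$. Let
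$\theta,A,g_0$ be as in that proposition.

Let $f:\tilde X\to G/K$ be an equivariant harmonic map. The target has
non-positive curvature, so the Bochner formula \cite{ES} gives
$\Delta|df|^2\ge-2|df|^2$. By the mean value inequality, the supremum of
$|df|^2$ on a unit ball is at most a universal constant times its integral over
the concentric ball of radius $2$. Write $\lambda(s)$ for the length of the
image under $f$ of a lift of the edge $s$. Summing over the edges, we get
$$
\sum_s\lambda(s)^2\le C_1E_X(\rho),\qquad C_1=C_1(\delta).
$$

There is $C_2>0$, depending only on $G$, with
$\log\|x^{\pm1}\|\le C_2\,\mathrm{dist}(K,xK)$ for all $x\in G$. Put
$\lambda_0=\kappa/(C_2A)$ and $\eta=\theta\lambda_0^2/C_1$. Declare $s$ bad if
$\lambda(s)>\lambda_0$. There are at most $\theta g$ bad edges, so Proposition
\ref{prop:graph} gives a system of $h\ge h_0$ handles at some vertex. After
conjugating $\rho$, we may assume that $f$ sends a lift of this vertex to the
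coset $K$. Each member $x$ of the system then satisfies
$$
\log\|\rho(x)^{\pm1}\|\le C_2\lambda_0A\log h=\kappa\log h .
$$
Proposition \ref{prop:poly} and Theorem \ref{thm:small} now give the result.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Representations in $\PU(p,q)$}

We first check that the sets in Theorem \ref{main} are non-empty for many types.
Let $|c|$ denote word length in the finitely generated group $\pi_1(G)$.

\begin{prop}\label{prop:nonempty}
There are $\delta_0,C>0$, depending only on $G$, such that
$\cL_g(c;\delta,\eta)$ is non-empty whenever $\delta\le\delta_0$, $\eta\le1$ and
$C(|c|+1)<\eta g$.
\end{prop}

\begin{proof}
Since $\tilde G$ is perfect, each generator of $\pi_1(G)$ and its inverse is the
type of some surface group representation. Fix finitely many such
representations, and also a dense one $(x,1,y,1)$, which has trivial type.
Juxtaposing $|c|$ of the former, the dense one, and trivial pairs, we obtain
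$\rho\in\cD_g$ of type $c$.

Build $X$ from pairs of pants with boundary curves of length $1$, in such a way
that each of these $|c|+1$ blocks is carried by a subsurface with one boundary
component, isometric to a fixed model. The injectivity radius is bounded below
by a universal constant. The flat $G/K$-bundle is trivial outside these
subsurfaces. Choose a section which is constant there, and which agrees with a
fixed model section on each subsurface. Its energy is $O(|c|+1)$.
\end{proof}

If $G$ is not of Hermitian type then $\pi_1(G)$ is finite, and every type occurs
for large $g$. Let now $G=\PU(p,q)$ with $p,q\ge1$. A polystable
$\U(p,q)$-Higgs bundle $(V\oplus W,\Phi)$, with $\deg V=a$ and $\deg W=b$, has a
monodromy representation in $G$ (see \cite{BGG}). Its type is the class of
$(a,b)$ in $\pi_1(G)=\ZZ^2/\ZZ(p,q)$. Its Toledo invariant
$$
\tau=2\,\frac{qa-pb}{p+q}
$$
satisfies the Milnor--Wood inequality $|\tau|\le\tau_M=\min\{p,q\}(2g-2)$.

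\begin{thm}\label{thm:upq}
For $0<\delta\le\delta_0$ there are $\eps>0$ and $g_0$ such that the following
holds when $g\ge g_0$ and $|\tau|\le\eps\tau_M$. The space of classes of
$\PU(p,q)$-representations of type $(a,b)$ contains a non-empty invariant open
set on which every $\Mod_g$-orbit is dense, and on which the symplectic measure
is the only invariant Radon measure up to a scalar. This set contains the
monodromy, whenever it is dense, of every polystable $\U(p,q)$-Higgs bundle of
degrees $(a,b)$ with $\|\Phi\|^2_{L^2}\le\eps g$, over every surface of genus
$g$ and injectivity radius at least $\delta$.
\end{thm}

\begin{proof}
The homomorphism $\tau:\pi_1(G)\to\RR$ has finite kernel and discrete image, so
$|c|=O(|\tau|+1)$. Now apply Proposition \ref{prop:nonempty} and Theorem
\ref{main}.
\end{proof}

\section{Finite coverings}

Every dense representation satisfies the hypothesis of Theorem \ref{thm:small}
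on some finite covering.

\begin{prop}\label{prop:cover}
Let $\rho$ be a dense representation of $\pi=\pi_1(\Sigma)$, and let $h\ge1$.
There is a finite covering of $\Sigma$ with a system of $h$ handles which $\rho$
maps into $U$.
\end{prop}

\begin{proof}
Realise $\pi$ as a cocompact Fuchsian group, acting on the circle at infinity.
Let $I^+$ and $I^-$ be disjoint open arcs. We claim that some $\gamma\in\pi$
with $\rho(\gamma)\in U$ maps the complement of $I^-$ into $I^+$.

Choose distinct $\gamma_n\in\pi$ with $\rho(\gamma_n)\to1$. After passing to a
subsequence, $\gamma_n$ converges to a point $\xi^+$ locally uniformly away from
a point $\xi^-$. Choose $u,v\in\pi$ with $u\xi^+\in I^+$ and $v\xi^-\in I^-$.
The elements $w$ with $wv\xi^+=u\xi^-$ lie in one coset of a cyclic group, whose
image is nowhere dense in $G$. So there is $w$ with $\rho(w)\in U$ and
$wv\xi^+\ne u\xi^-$. The elements
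$$
(u\gamma_nu^{-1})\,w\,(v\gamma_nv^{-1})
$$
converge to $u\xi^+$ locally uniformly away from $v\xi^-$, and their images
converge to $\rho(w)$. This proves the claim.

Take the $4h$ arcs, with disjoint closures, which are paired by the standard
generators of a Fuchsian Schottky group uniformising the interior of $S_h$.
Replace the generators by elements given by the claim. By the ping-pong lemma
they generate a subgroup of $\pi$ whose quotient surface is again the interior
of $S_h$, with these elements as standard generators. By Scott's theorem
\cite{Sc}, a compact subset of a covering of $\Sigma$ with finitely generated
fundamental group embeds in an intermediate finite covering. We apply this to a
compact core.
\end{proof}

\begin{thm}\label{thm:covers}
Let $\rho_1,\rho_2$ be dense representations in $G$ of the fundamental groups of
closed oriented surfaces $\Sigma_1,\Sigma_2$. The following are equivalent.
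\begin{itemize}
\item[(i)] $o(\rho_1)/\chi(\Sigma_1)=o(\rho_2)/\chi(\Sigma_2)$ in
$\pi_1(G)\otimes\QQ$.
\item[(ii)] There are a closed oriented surface $\Sigma$ and
orientation-preserving finite coverings $p_i:\Sigma\to\Sigma_i$ such that
$[p_2^*\rho_2]$ is a limit of mapping class group translates of $[p_1^*\rho_1]$.
\end{itemize}
\end{thm}

\begin{proof}
The type is locally constant and invariant, and both $o$ and $\chi$ are
multiplied by the degree of a covering. Hence (ii) implies (i).

Assume (i). Since $G$ is connected, the restriction of a dense representation to
a subgroup of finite index is dense. By Proposition \ref{prop:cover} we may
assume that each $\rho_i$ maps a system of $n_0+1$ handles into $U$. Using the
last of these handles, we get connected cyclic coverings of $\Sigma_i$ of every
degree to which the first $n_0$ handles lift. Let $t$ be the order of the
torsion subgroup of $\pi_1(G)$, and take the coverings of degrees
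$t|\chi(\Sigma_2)|$ and $t|\chi(\Sigma_1)|$ respectively. They have the same
genus $g$, and by (i) the two pull-backs have the same type $c$. By Theorem
\ref{thm:small} both lie in $\cP_g(c)$, and Theorem \ref{thm:local} gives (ii).
\end{proof}

\begin{rmk}
Condition (i) is automatic unless $G$ is of Hermitian type. In that case it says
that the ratios $\tau/\chi$ of the Toledo invariant to the Euler characteristic
agree. In the theorem of Kahn and Markovic \cite{KM} the coverings depend on the
accuracy required, whereas here one pair of coverings gives every accuracy.
\end{rmk}

\end{document}
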